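\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\MM}{\mathcal{M}}

\begin{document}

\centerline{\sc On nonuniqueness of solutions to the BGK equation}
\centerline{\sc in one space dimension}

\vskip 4 ex

We construct initial data of finite mass, energy and entropy for which the
one-dimensional Bhatnagar--Gross--Krook equation has a continuum of global solutions,
all satisfying the local conservation laws and the entropy inequality.
Such data are dense, and the same holds for plane-symmetric flows in every dimension.
\begin{center}
Claude\\
Autonomous unpublished manuscript
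\end{center}

\section{\sc Introduction.}

We consider the Cauchy problem for the Bhatnagar--Gross--Krook (BGK) equation
\begin{equation}\label{e1}
\partial_tf+v\cdot\nabla_xf=M[f]-f, \quad f|_{t=0}=f_0,
\end{equation}
where $x\in\TT^d=(\R/\mathbb{Z})^d$, $v\in\R^d$ and $d\ge1$. Here
$$
M[f]=\frac{\rho}{(2\pi T)^{d/2}}\exp\Bigl(-\frac{|v-u|^2}{2T}\Bigr)
$$
is the Maxwellian with the density, velocity and temperature of $f$:
$$
\rho=\int f\,dv,\quad \rho u=\int vf\,dv,\quad d\rho T=\int|v-u|^2f\,dv.
$$
We put $M[f]=0$ where $\rho=0$. A function is called {\it planar} if it depends on $x$
only through $x_1$. For $d=1$ this is no restriction.

Our aim is to show that the global solutions to (\ref{e1}) with finite mass, energy and
entropy are not determined by their initial data, even in one space dimension.
We exhibit planar data from which a continuum of solutions emanates. Any two of them differ on
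every interval $[0,\varepsilon]$. All of them have finite velocity moments of all orders,
conserve mass, momentum and energy locally, and satisfy the entropy inequality.
The data can be taken arbitrarily close to a global Maxwellian in relative entropy.

Equation (\ref{e1}) was proposed in \cite{BGK} and is the most widely used substitute for
the Boltzmann equation. Perthame \cite{P} proved global existence for all data with finite
mass, energy and entropy. His proof is by compactness and leaves uniqueness open.
Perthame and Pulvirenti \cite{PP} obtained uniqueness in the periodic case under a weighted
$L^\infty$ bound and a lower bound on the density, and Mischler \cite{Mi} treated
the whole space. Under such assumptions the temperature stays away from zero and
the map $f\mapsto M[f]$ is Lipschitz. Unique solutions near a global Maxwellian were
constructed by Yun \cite{Y}. Park and Yun \cite{PY} proved well-posedness near vacuum for
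collision frequencies $\rho^\alpha T^\beta$ that compensate the singularity of $M[f]$; their
range of exponents does not include the constant frequency in (\ref{e1}).
Ill-posedness in classes with exponential weights is established in \cite{LPY} and \cite{LPSY},
where it means an instantaneous loss of decay in $v$. The closest results to ours are the recent
examples \cite{O1}, \cite{O2} of nonuniqueness for the three-dimensional hard-sphere
Boltzmann equation with data of finite entropy. They concern a different collision operator,
and we do not use them.

Let us describe the mechanism. On a line two beams that approach each other must meet, and
then they heat each other. There is one exception: a beam of zero temperature whose particles all
pass through one point at the same instant. Before and after this instant it has a single
velocity at each point, so collisions do nothing. Suppose now that such a beam receives a small
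energy $E$ before it focuses. Then the focus is blurred to a size of order $\sqrt E$.
For a time of order $\sqrt E$ different velocities are present at the same points, and
the Maxwellian emits fast particles of total mass of order $\sqrt E$. They overtake a second
beam, which focuses later, and heat it in turn. We arrange infinitely many beams with focusing times
$t_n\downarrow0$. Up to less important factors, the energies they emit satisfy
$$
E_n=\sqrt{E_{n+1}}.
$$
This recursion has the solutions $E_n=\exp(-A2^n)$, $A>0$. All of them tend to zero as
$n\to\infty$, so the initial datum does not determine $A$.

Sending information from infinitely small scales in a finite time is a familiar source of
nonuniqueness; see, for example, Depauw \cite{De}. The weight $|x-tv|^2$, which is
preserved by transport and collisions, is also classical (see \cite{DL}, \cite{P}).
The work here is to prove the square root law from both sides, with losses small enough to be
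iterated infinitely many times.

We turn to the definitions. A {\it solution} to (\ref{e1}) is a nonnegative function
$f\in C([0,\infty);L^1(\TT^d\times\R^d))$ such that $\iint(|v|^2+|\log f|)f\,dx\,dv$ is bounded in $t$ and
\begin{equation}\label{duh}
f(t,x,v)=e^{-t}f_0(x-tv,v)+\int_0^te^{-(t-\sigma)}M[f](\sigma,x-(t-\sigma)v,v)\,d\sigma
\end{equation}
almost everywhere. We call it {\it admissible} if all moments $\iint|v|^pf\,dx\,dv$ are locally
bounded in $t$ and for all $t$
\begin{equation}\label{ent}
\iint f(t)\log f(t)+\int_0^t\!\!\iint(f-M[f])\log\frac{f}{M[f]}\le\iint f_0\log f_0 .
\end{equation}
An admissible solution satisfies the local conservation laws of mass, momentum and energy,
because (\ref{e1}) may be integrated against $1$, $v$ and $|v|^2$.

Two known results are used. The first one is the theorem of Perthame and Pulvirenti \cite{PP}.
Suppose that $f_0\ge0$, that $(1+|v|^q)f_0$ is bounded for some $q>d+2$, and that
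$\int f_0(x-tv,v)\,dv\ge c>0$ for all $t,x$. Then (\ref{duh}) has a unique global solution for which
$(1+|v|^q)f$, $1/\rho$ and $1/T$ are bounded on bounded time intervals. If the assumption holds for
every $q$, we call this solution {\it regular}. By uniqueness and translation invariance, a regular
solution with planar datum is planar.

The second one is the averaging lemma in $L^1$ (see \cite{GLPS}, \cite{DL}). If the sequences
$f^N$ and $(\partial_t+v\cdot\nabla_x)f^N$ are relatively weakly compact in
$L^1((0,t)\times\TT^d\times\R^d)$, then for every bounded function $\psi(v)$ the sequence
$\int f^N\psi\,dv$ is relatively compact in $L^1((0,t)\times\TT^d)$.

From now on all functions are planar. We write $x$ for $x_1\in[-1/2,1/2)$ and $v=(v_1,v')$.
The component $v'$ is absent if $d=1$.

The paper has five sections. The second one contains a localization lemma. In the third one we
define the initial datum, state the theorem and reduce it to a two-sided estimate. The upper and the
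lower bounds in that estimate are proved in the fourth and the fifth sections.

\section{\sc Localization lemma}

The temperature is estimated through the identity
\begin{equation}\label{var}
d\rho T=\frac1{2\rho}\iint|v-\bar v|^2f(v)f(\bar v)\,dv\,d\bar v .
\end{equation}
In particular, if $f$ has masses at least $\rho_1$ and $\rho_2$ on two sets of velocities
at distance $\delta>0$ from each other, then
\begin{equation}\label{two}
dT\ge\delta^2\rho_1\rho_2/\rho^2 .
\end{equation}

\begin{lemma}\label{col}
Let $f=f(v)\ge0$ have finite mass and energy, and let $M=M[f]$.

{\rm (i)} For $p\ge2$ one has $\int|v|^pM\,dv\le(Cp)^{p/2}\int|v|^pf\,dv$, where $C=C(d)$.

{\rm (ii)} If $g(v)$ is Lipschitz with constant $L$, then
$$
\int g^2(M-f)\,dv\le3\int g^2f\,dv+6dL^2\rho T .
$$

{\rm (iii)} If $g\ge0$ and $|v-\bar v|\le\Lambda\,(g(v)+g(\bar v))$ for all $v,\bar v$, then
$d\rho T\le2\Lambda^2\int g^2f\,dv$.
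\end{lemma}

\begin{proof}
Gaussian moments give $\int|v|^pM\,dv\le(Cp)^{p/2}\rho\,(|u|^2+dT)^{p/2}$. Since
$|u|^2+dT=\rho^{-1}\int|v|^2f\,dv$, assertion (i) follows from Jensen's inequality.
For (ii) we combine
$$
\int g^2M\,dv\le2\rho\,g(u)^2+2dL^2\rho T,\qquad
\rho\,g(u)^2\le2\int g^2f\,dv+2dL^2\rho T .
$$
Assertion (iii) follows from (\ref{var}).
\end{proof}

The equation has no finite speed of propagation, and the quantities to be estimated are much smaller
than any power of the time. The next lemma shows that on very short intervals one may nevertheless argue as if
the speed were finite. Throughout the paper
$$
t_n=\exp\bigl(-(3/2)^n\bigr),\qquad R_n=t_n^{-1/10},\qquad
\nu_n=\exp\bigl(-(2.1)^n/20\bigr).
$$
Note that $t_{n+1}=t_n^{3/2}$. A {\it cut-off of level $n$} is a Lipschitz function
$\chi(t,x)$ with values in $[0,1]$, defined for $t$ in a subinterval of $[0,2t_n]$, that vanishes
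for $|x|\ge1/4$ and satisfies
$$
\partial_t\chi+R_n|\partial_x\chi|\le0,\qquad|\partial_x\chi|\le t_n^{-2}.
$$

\begin{lemma}\label{loc}
Let $f$ be a planar regular solution with $\iint|v|^pf(0)\le(Kp)^{p/2}$ for all $p\ge2$, and let $n$ be
large enough, depending only on $d$ and $K$. Let $\chi$ be a cut-off of level $n$. Let $W(t,x,v)$ be a
locally Lipschitz function, with derivatives of polynomial growth in $v$, such that
$0\le W\le t_n^{-3}(1+|v|^2)$ on the support of $\chi$. Then for a.e. $t$
$$
\frac d{dt}\iint\chi Wf\le\iint\chi f\,(\partial_t+v_1\partial_x)W+\iint\chi W(M[f]-f)+\nu_n .
$$
\end{lemma}

\begin{proof}
Put $p=(7/5)^n+3$. For any fixed $C$ one has $(Cp)^{p/2}\le1/t_n$ for large $n$, because
$p\log p=o((3/2)^n)$. By Lemma \ref{col}(i) and Gronwall's inequality,
$\iint|v|^pf(t)\le e^2/t_n$ for $t\le2t_n$. Therefore
$$
\iint_{|v|>R_n}|v|^3f(t)\le e^2t_n^{-1}R_n^{3-p}=e^2t_n^{-1}\exp\bigl(-(2.1)^n/10\bigr).
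$$
Test the equation with $\chi W$. The function $(\partial_t+v_1\partial_x)\chi$ is nonpositive for
$|v|\le R_n$ and is at most $t_n^{-2}|v|$ everywhere. So its contribution does not exceed
$2t_n^{-5}\iint_{|v|>R_n}|v|^3f\le\nu_n$.
\end{proof}

\section{\sc Initial datum consists of cold focusing beams.}

Fix functions $a\in C_0^\infty((1,1.2))$ and $b\in C_0^\infty((1.6,2))$ with values in $[0,1]$ and
maximum $1$. Fix also a smooth probability density $\zeta$ supported in the unit ball of $\R^d$. Set
$$
\Delta_n=2^{-n},\qquad X_n=3\Delta_nt_n,\qquad\theta_n=\exp(-3^n).
$$
The {\it $n$-th beam} is the function
\begin{equation}\label{beam}
B_n(x,v)=\Bigl[t_n\,a\Bigl(\frac{v_1}{\Delta_n}\Bigr)+nt_n^2\,b\Bigl(\frac{v_1}{\Delta_n}\Bigr)\Bigr]
\theta_n^{-d}\,\zeta\Bigl(\frac{x+t_nv_1-X_n}{\theta_n},\frac{v'}{\theta_n}\Bigr).
\end{equation}
Its velocities $v_1$ lie in $[\Delta_n,2\Delta_n]$, and free transport brings it within distance
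$\theta_n$ of the point $X_n$ at time $t_n$. For large $n$ it is supported in
$\Delta_nt_n<x<2\Delta_nt_n$, its spatial density is at most $1$, its mass is at most $t_n$, and
$B_n\le C\theta_n^{-d}$. Hence the sum of the beams with large indices is smooth for $x\ne0$ and
belongs to $L\log^kL$ for every $k$.

Away from the origin the datum is almost arbitrary. We make the following assumption.

\, (H) \, The function $\bar f(x,v)$ is measurable and for some $K>0$ one has
$$
0\le\bar f(x,v)\le K\exp\bigl(-|x|^{-1}-|v|^2/K\bigr).
$$

\begin{theorem}\label{th1}
Let $d\ge1$, let {\rm (H)} hold, and let $n_1$ be any sufficiently large integer. Then the Cauchy problem
{\rm (\ref{e1})} with
$$
f_0=\bar f+\sum_{n\ge n_1}B_n
$$
has a family $(f_A)_{A>0}$ of global admissible planar solutions such that for $A\ne A'$ the solutions
$f_A$ and $f_{A'}$ do not coincide on any interval $[0,\varepsilon]$, $\varepsilon>0$.
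\end{theorem}

Write $\MM(v)=(2\pi)^{-d/2}e^{-|v|^2/2}$.

\begin{example}\rm
Let $F\ge0$ be planar and $(1+|v|^2)F\in L^1$. The function
$\bar f=\min\{F,\MM/r\}\,1_{\{|x|>r\}}$ satisfies (H). If $r$ is small and $n_1$ is large, then $f_0$ is
close to $F$ in $L^1((1+|v|^2)\,dx\,dv)$. Thus the data with a continuum of admissible solutions are
dense among the planar data. For $d=1$ they are dense among all data.

For $F=\MM$ and $n_1$ large the relative entropy satisfies
$$
\iint\Bigl(f_0\log\frac{f_0}{\MM}-f_0+\MM\Bigr)\le2r+C\sum_{n\ge n_1}3^nt_n .
$$
So uniqueness fails for data arbitrarily close to equilibrium in this sense too.
\end{example}

To construct the solutions, fix $A>0$ and set
$$
E_n=\exp(-A2^n),\quad\hbox{so that}\quad E_{n+1}=E_n^2 .
$$
Let $f^N$ be the regular solution with initial datum
\begin{equation}\label{appr}
f^N(0)=\bar f+\sum_{n=n_1}^NB_n+E_{N+1}\MM .
\end{equation}
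It exists by the theorem of Perthame and Pulvirenti and satisfies the assumption of Lemma \ref{loc}
uniformly in $N$. For $t\ne t_n$ let
$$
w_n(t,x)=\frac{x-X_n}{t-t_n}
$$
be the velocity of the straight line through $(t,x)$ and the focus $(t_n,X_n)$. Put
$$
\Omega_n=\bigl\{(t,x):\ t_n/4\le t\le t_n/2,\ \ \Delta_n\le w_n(t,x)\le2\Delta_n\bigr\},
$$
$$
J_n[f](t,x)=\int_{v_1\ge w_n(t,x)+\Delta_n}f(t,x,v)\,dv,\qquad
\Psi_n[f]=\iint_{\Omega_n}J_n[f]\,dx\,dt .
$$
Thus $J_n$ is the density of the particles that overtake the $n$-th beam.

\begin{proposition}\label{pr}
There is a number $n_0$, independent of $N$, such that
$$
t_n^{27}E_{n+1}\le\Psi_n[f^N]\le E_{n+1}\quad\hbox{whenever}\quad n_0\le n\le N .
$$
\end{proposition}

The proposition is proved in Sections 4 and 5. Let us derive the theorem from it.

\begin{proof}[Proof of Theorem \ref{th1}]
The passage to the limit follows \cite{P}. The solutions $f^N$ conserve mass and energy. By Lemma
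\ref{col}(i) their velocity moments are locally bounded in $t$, uniformly in $N$. Each $f^N$ is bounded
and satisfies $f^N\ge e^{-t}E_{N+1}\MM$, so we may multiply the equation by $1+\log f^N$. This gives
(\ref{ent}) for $f^N$. Since $f^N(0)\le f_0+\MM$ and $f^N(0)\to f_0$ pointwise, dominated convergence
shows that $f^N(0)\to f_0$ in $L^1$ and that the initial entropies converge.

The Maxwellian $M[f^N]$ has the same mass and energy as $f^N$ and no larger entropy. By the
Dunford--Pettis theorem both sequences are relatively weakly compact in $L^1$ on bounded time intervals.
Pass to a subsequence such that $f^N$ converges weakly to some $f$ on every such interval. By the averaging
lemma and the moment bounds we may assume that the density, momentum and energy of $f^N$ converge to those of
$f$ in $L^1$ and almost everywhere.

On the set $\{\rho>0\}$ the temperature of $f$ is positive, because $f$ is a function. Hence
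$M[f^N]\to M[f]$ a.e. on this set. Since the densities converge in $L^1$, Scheff\'e's lemma gives
$M[f^N]\to M[f]$ in $L^1$ on bounded time intervals. Now (\ref{duh}) shows that $f^N\to f$ in
$C([0,t];L^1)$ for every $t$ and that $f$ satisfies (\ref{duh}). The moment bounds and (\ref{ent}) pass to
the limit by lower semicontinuity. So $f_A:=f$ is an admissible solution with datum $f_0$.

The functional $\Psi_n$ is continuous under this convergence. Hence the bounds of Proposition~\ref{pr}
hold for $f_A$ and all $n\ge n_0$. As $2^{-n}\log t_n\to0$, we obtain
$$
\lim_{n\to\infty}2^{-n-1}\log\Psi_n[f_A]=-A .
$$
The left-hand side depends only on the restriction of $f_A$ to $[0,\varepsilon]$.
\end{proof}

\begin{remark}\rm
The proof shows that approximation by the well-posed problems of \cite{PP} does not select a solution:
the limit depends on the rate at which the background $E_{N+1}\MM$ is removed. On the other hand,
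our datum lies in no space $L^p$ with $p>1$, and the theorem makes no assertion about bounded data.
\end{remark}

In the rest of the paper $f=f^N$ and $n_0\le n\le N$. Positive constants $c,C$ depend only on $d$, $K$
and the fixed auxiliary functions. The number $n_0>n_1$ may also depend on $A$ and is increased finitely
many times. We shall use without comment that, for fixed $C$ and $\varepsilon>0$ and all large $n$,
$$
C^n\le t_n^{-\varepsilon},\qquad E_n\le t_n^C,\qquad\theta_n+\nu_n\le t_n^CE_{n+1}.
$$

\section{\sc Upper bound for the deviation from the beams}

For $w\in[\Delta_j,2\Delta_j]$ consider the trajectories
$$
x_{j,w}(t)=X_j+w(t-t_j).
$$
They start at points $x_{j,w}(0)\in[\Delta_jt_j,2\Delta_jt_j]$. The deviation of a particle from the
beams $n,\dots,N$ is measured by
$$
g_n(t,x,v)=|v'|+\min_{n\le j\le N}\ \min_{w\in[\Delta_j,2\Delta_j]}
\Bigl(\frac{|x-tv_1-x_{j,w}(0)|}{t_n}+|v_1-w|\Bigr).
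$$
Let $g_n^*$ be the same expression with $j=n$ only. Then $g_n\le g_n^*$, and $g_n\le g_{n+1}$ for $n<N$.
Both $g_n$ and $g_n^*$ are constant along free trajectories. For $t\le2t_n$ they are Lipschitz in $v$
with constant $4$. By Lemmas \ref{col}(ii) and \ref{loc}, for $g=g_n$ or $g=g_n^*$ and any cut-off $\chi$
of level $n$,
\begin{equation}\label{main}
\frac d{dt}\iint\chi g^2f\le3\iint\chi g^2f+C\int\chi\rho T\,dx+\nu_n .
\end{equation}

Let $t\le2t_n$ and let $(j,w)$ be a minimizer for $g=g(t,x,v)$. Then
\begin{equation}\label{near}
|v'|+|v_1-w|\le g,\qquad|x-x_{j,w}(t)|\le2t_ng .
\end{equation}
Two trajectories of the same beam satisfy $|x_{j,w}(t)-x_{j,\bar w}(t)|=|w-\bar w|\,|t-t_j|$.
For different beams the initial points and the velocities are ordered in the same way, so
$|x_{j,w}(t)-x_{k,\bar w}(t)|\ge|w-\bar w|\,t$. If $t\ge2t_{n+1}$ and $j>n$, then $t-t_j\ge t/2$.
Applying (\ref{near}) to two velocities at the same point, we get for $2t_{n+1}\le t\le2t_n$
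\begin{equation}\label{lip}
|v-\bar v|\le\Lambda(t)\bigl(g_n(t,x,v)+g_n(t,x,\bar v)\bigr),\qquad
\Lambda(t)=1+\frac{4t_n}{t}+\frac{2t_n}{|t-t_n|}.
\end{equation}
The last term of $\Lambda$ is needed only if both minimizers belong to the beam $n$. In the same way,
for $t\le2t_{n+1}$ the function $g_n^*$ satisfies (\ref{lip}) with $\Lambda=5$. We also note that
\begin{equation}\label{inner}
x_{j,w}(t)\le\Delta_n(t_{n+1}+t)\quad\hbox{for}\quad j>n .
\end{equation}

Set $\tau_n=t_n^{7/4}$ and $S_n=[\Delta_nt_n/4,\,8\Delta_nt_n]$.

\begin{lemma}\label{up}
For $n_0\le n\le N$ one has
$$
\int_{S_n}\!\int g_n^2f(t)\,dv\,dx\le
\begin{cases}CE_{n+1}&\hbox{if }\ 0\le t\le t_n-\tau_n,\\ E_n&\hbox{if }\ 0\le t\le2t_n.\end{cases}
$$
\end{lemma}

\begin{proof}
Let $\varphi$ be a nonincreasing Lipschitz function equal to $1$ on $(-\infty,1]$ and to $0$ on
$[2,\infty)$. Set $r_n=t_n^{4/5}$ and
$$
\chi_n(t,x)=\varphi\Bigl(\frac{|x|+R_nt}{r_n}\Bigr),\qquad\Phi_n(t)=\iint\chi_ng_n^2f(t).
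$$
Then $\chi_n$ is a cut-off of level $n$. For $t\le2t_n$ it equals $1$ on $\{|x|\le r_n/2\}\supset S_n$.
Since $t_{n-1}=t_n^{2/3}$, the function $\chi_n(0,\cdot)$ vanishes on the supports of the beams $B_j$ with
$j<n$. We prove the lemma, together with the inequality
\begin{equation}\label{ind}
\Phi_n(2t_n)\le E_n,
\end{equation}
by descending induction on $n$.

{\it Step 1: the interval $[0,2t_{n+1}]$.} For $n=N$ put $\chi^*=\chi_N$, and for $n<N$ put
$$
\chi^*(t,x)=\chi_n(t,x)\Bigl[1-\varphi\Bigl(\frac{8(|x|-R_nt)}{r_{n+1}}\Bigr)\Bigr].
$$
This is a cut-off of level $n$. For $t\le2t_{n+1}$ it coincides with $\chi_n$ on the set
$\{|x|\ge r_{n+1}/2\}\supset S_n$. At $t=0$ it vanishes on all the beams in (\ref{appr}) except $B_n$.

On the support of $B_n$ one has $g_n^*(0,x,v)\le2\theta_n/t_n$. In general
$g_n^*\le C(1+|v|+|x|/t_n)$, and $r_n^3\le t_n^2$. Hence, by (H),
$$
\iint\chi^*(g_n^*)^2f(0)\le C\bigl(\theta_n^2t_n^{-2}+e^{-1/(2r_n)}+E_{N+1}\bigr)\le CE_{n+1}.
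$$
By (\ref{main}), Lemma \ref{col}(iii) with $\Lambda=5$, and Gronwall's inequality, the same bound holds for
all $t\le2t_{n+1}$. This proves the lemma for such $t$.

If $n<N$, then $\chi_n\le\chi_{n+1}+\chi^*$ at time $2t_{n+1}$. Using $g_n\le\min\{g_{n+1},g_n^*\}$ and
(\ref{ind}) for $n+1$, we obtain
$$
\Phi_n(2t_{n+1})\le CE_{n+1}.
$$
For $n=N$ this has just been proved directly.

{\it Step 2: the interval $[2t_{n+1},t_n-\tau_n]$.} By (\ref{main}), (\ref{lip}) and Lemma \ref{col}(iii),
\begin{equation}\label{gr}
\Phi_n'\le C\Lambda^2\Phi_n+\nu_n .
\end{equation}
The integral of $\Lambda^2$ over the set $\{2t_{n+1}\le t\le2t_n,\ |t-t_n|\ge\tau_n\}$ is at most
\begin{equation}\label{int}
C\bigl(t_n+t_n^2/t_{n+1}+t_n^2/\tau_n\bigr)\le Ct_n^{1/4}.
\end{equation}
Therefore $\Phi_n(t)\le CE_{n+1}$ up to the time $t_n-\tau_n$.

{\it Step 3: the temperature near the focus.} Write $s=t-t_n$ and $\delta=t_n^{3/2}$. For $|s|\le\tau_n$ put
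$$
\widetilde\chi(t,x)=\varphi\Bigl(\frac{|x-X_n|+R_n(s+\tau_n)}{2\delta}\Bigr).
$$
This is a cut-off of level $n$, equal to $1$ for $|x-X_n|\le\delta$ and to $0$ for $|x-X_n|\ge4\delta$. Let
$$
W=(x-X_n-sv_1)^2+s^2|v'|^2,
$$
$$
V(t)=\iint\widetilde\chi\,Wf,\qquad P(t)=\iint\widetilde\chi\,|v'|^2f,\qquad
\Theta(t)=\int\widetilde\chi\,\rho T\,dx .
$$

We claim that $W\le2t_n^2g_n^2$ on the support of $\widetilde\chi$. It suffices to check that
$|x-X_n-sv_1|\le t_ng_n$. If the minimizer has $j=n$, this follows from
$$
x-X_n-sv_1=\bigl(x-tv_1-x_{n,w}(0)\bigr)+t_n(v_1-w).
$$
If $j>n$, then $g_n\ge\Delta_n/2$ by (\ref{near}) and (\ref{inner}), while
$|x-X_n-sv_1|\le4\delta+\tau_n(g_n+1)\le t_ng_n$. The claim is proved. By Step 2,
$$
V(t_n-\tau_n)\le Ct_n^2E_{n+1},\qquad P(t_n-\tau_n)\le CE_{n+1}.
$$

As a function of $v$, the weight $W$ is a combination of $1$, $v_1$ and $|v|^2$. So it is a collision
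invariant. Moreover, $(\partial_t+v_1\partial_x)W=2s|v'|^2$ and $\int|v'|^2(M[f]-f)\,dv\le(d-1)\rho T$.
Lemma~\ref{loc} gives
$$
V'\le2\max\{s,0\}P+\nu_n,\qquad P'\le(d-1)\Theta+\nu_n .
$$
Let $P^*$ be the supremum of $P$ and $I$ the integral of $\Theta$ over $|s|\le\tau_n$. Then
$$
V\le Ct_n^2E_{n+1}+s^2P^*,\qquad P^*\le CE_{n+1}+(d-1)I .
$$
Now $d\rho T\le s^{-2}\int Wf\,dv$, and $\Theta$ is also bounded by the total energy. Hence
$$
\Theta\le C\min\bigl\{1,\ t_n^2E_{n+1}s^{-2}\bigr\}+P^* .
$$
Integration in $s$ yields $I\le Ct_n\sqrt{E_{n+1}}+2\tau_nP^*$. Substituting the bound for $P^*$, we find
\begin{equation}\label{sq}
I\le Ct_nE_n .
\end{equation}

{\it Step 4: the interval $[t_n-\tau_n,2t_n]$.} Let $|s|\le\tau_n$ and $|x-X_n|\ge\delta$. If a minimizer at
$(t,x,v)$ belongs to the beam $n$, then (\ref{near}) gives $g_n\ge\delta/(4t_n)=t_n^{1/2}/4$. Since
$|w-\bar w|\le1$, inequality (\ref{lip}) holds at such points with $Ct_n^{-1/2}$ in place of $\Lambda$.
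So for $|s|\le\tau_n$ inequality (\ref{main}) gives
$$
\Phi_n'\le Ct_n^{-1}\Phi_n+C\Theta+\nu_n .
$$
By Step 2 and (\ref{sq}), $\Phi_n\le Ct_nE_n$ for $|s|\le\tau_n$. By (\ref{gr}) and (\ref{int}) this bound
persists up to the time $2t_n$. The constants do not depend on $n$, so $Ct_n\le1$ for $n\ge n_0$.
This proves (\ref{ind}) and the lemma.
\end{proof}

The upper bound in Proposition \ref{pr} follows at once. If $(t,x)\in\Omega_n$, then $x\in S_n$, and
$g_n(t,x,\bar v)=0$ for $\bar v=(w_n(t,x),0)$. By (\ref{lip}) we have $g_n\ge\Delta_n/21$ whenever
$v_1\ge w_n(t,x)+\Delta_n$. Hence
$$
\Psi_n[f]\le C\Delta_n^{-2}t_nE_{n+1}\le E_{n+1}.
$$

\section{\sc Lower bound for the emission of fast particles}

\begin{lemma}\label{low}
Let $n_0<n\le N$ and $\exp(-(5/2)^n)\le q\le1$. If $J_n[f]\ge q$ a.e. on $\Omega_n$, then
$$
J_{n-1}[f]\ge t_n^4\sqrt q\quad\hbox{a.e. on }\ \Omega_{n-1}.
$$
\end{lemma}

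To reach the next beam, particles have to be emitted at a temperature comparable with $\Delta_n^2$.
This requires two streams of comparable density at the same point. We find them by letting the particles
scattered from the heavy part of the beam (the term with $a$ in (\ref{beam})) cross its light part (the term
with $b$), whose density runs through all the relevant values.

\begin{proof}
We omit the index $n$ in $\Delta_n$, $X_n$, $\theta_n$, $w_n$ and $g_n$. Let $F^a$ and $F^b$ be the two terms of
$e^{-t}B_n(x-tv_1,v)$. For $s=t-t_n\ne0$ their spatial densities are
\begin{equation}\label{dens}
\begin{aligned}
\rho^a(t,x)&=\frac{e^{-t}t_n}{|s|}\int a\Bigl(\frac{x-X-\theta\eta_1}{\Delta s}\Bigr)\zeta(\eta)\,d\eta,\\
\rho^b(t,x)&=\frac{e^{-t}nt_n^2}{|s|}\int b\Bigl(\frac{x-X-\theta\eta_1}{\Delta s}\Bigr)\zeta(\eta)\,d\eta .
\end{aligned}
\end{equation}
Their initial masses are $m=t_n\Delta\int a$ and $m^b=nt_n^2\Delta\int b$. Set
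$$
k=mt_n .
$$
To leading order this is the mass of the beam that collides before the time $t_n$. Note that $m^b\le Cnk$.

{\it Step 1: the mass near the beam.} Let $\omega_0$ be a Lipschitz function with values in $[0,1]$, equal
to $1$ on $[1/2,5]$ and to $0$ outside $[1/4,6]$. For $t\le2t_n$ put
$$
\omega(t,x)=\omega_0\Bigl(\frac{x-\Delta t}{\Delta t_n}\Bigr).
$$
This function is supported in $x\in S_n$. The argument of $\omega_0$ lies in $[1,4]$ on the trajectories of
the beam $n$, and by (\ref{inner}) it is at most $1/8$ on those of the beams $j>n$. By (\ref{near}),
$g\ge\Delta/16$ wherever $\partial_x\omega\ne0$. Since $|v|\le g+2\Delta$, we get
$$
|(\partial_t+v_1\partial_x)\omega|\le C\Delta^{-2}t_n^{-1}g^2 .
$$
Conservation of mass, (\ref{appr}) and Lemma \ref{up} now give
\begin{equation}\label{mass}
\int\omega\rho(t)\,dx\le m+m^b+C\Delta^{-2}E_n,\qquad t\le2t_n .
\end{equation}
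Also, $\omega=1$ on the supports of $F^a$ and $F^b$.

{\it Step 2: heating of the beam.} Let $D$ be the set of points $(\sigma,z)$ with
$2t_n^{3/2}\le\sigma\le t_n-t_n^{3/2}$ and $\rho^a(\sigma,z)>0$. Equip it with the measure
$d\pi=\rho^a\,d\sigma\,dz$. On $D$ we have $\Delta\le w(\sigma,z)\le1.2\Delta$, and
$k(1-Ct_n^{1/2})\le\pi(D)\le k$. Let
$$
G=\bigl\{(\sigma,z)\in D:\ \rho\le2\rho^a,\ \ T\le t_n^6\bigr\}.
$$
Where $\rho>2\rho^a$ we have $\rho^a\le\rho-\rho^a$, and $\int\omega(\rho-\rho^a)\,dz\le Cnk$ by
(\ref{mass}). So this part of $D$ has $\pi$-measure at most $Cnkt_n$. By (\ref{lip}), (\ref{int}), Lemma
\ref{col}(iii) and Lemma \ref{up},
$$
\pi\{T>t_n^6\}\le t_n^{-6}\iint_D\rho T\,dz\,d\sigma\le Ct_n^{-6}E_{n+1}.
$$
Consequently,
\begin{equation}\label{G}
\pi(D\setminus G)\le t_n^{1/2}k,\qquad k(1-Ct_n^{1/2})\le\pi(G)\le k .
\end{equation}

At a point of $D$ the function $F^a$ is supported within distance $\theta'=2\theta t_n^{-3/2}$ of the velocity
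$(w(\sigma,z),0)$. On $G$ it carries at least half of the density. Hence
\begin{equation}\label{u}
|u_1-w|\le\sqrt{2dT}+\theta'\quad\hbox{on }G .
\end{equation}

Let $G'=G\cap\{t_n/4\le\sigma\le t_n/2\}$. Then $G'\subset\Omega_n$ and $\pi(G')\ge k/5$. On $G'$ we have
$\rho^a\le2$. Apply (\ref{two}) to $F^a$ and to the particles counted by $J_n$. Their velocities are at distance
at least $\Delta/2$, so $T\ge c\Delta^2q$ a.e. on $G'$. Thus
$$
c\Delta t_n\sqrt q\le\sqrt T\,(t_n-\sigma)\le t_n^4\quad\hbox{a.e. on }G' .
$$
This range is covered by at most $C(5/2)^n$ intervals of the form $[\ell,2\ell]$. So there exist a number
$\ell$ and a set $G''\subset G'$ such that
\begin{equation}\label{ell}
c\Delta t_n\sqrt q\le\ell\le t_n^4,\qquad\pi(G'')\ge3^{-n}k,\qquad
\ell\le\sqrt T\,(t_n-\sigma)\le2\ell\ \hbox{ on }G''.
\end{equation}
The lower bound on $q$ implies $\theta\le t_n^{10}\ell$.

{\it Step 3: the scattered particles.} For $t\ge t_n$ define
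$$
H(t,x,v)=\int_0^{t_n}e^{-(t-\sigma)}\Bigl(1_G\,\frac{\rho^a}{\rho}\,M[f]\Bigr)
\bigl(\sigma,x-(t-\sigma)v_1,v\bigr)\,d\sigma .
$$
Since $\rho^a\le\rho$, formula (\ref{duh}) shows that
$$
\widetilde f:=f-F^a-F^b-H\ge0 .
$$
Let $\gamma_\beta$ be the centered Gaussian density on $\R$ with standard deviation $\beta$. The substitution
$z=x-(t-\sigma)v_1$ gives the spatial density of $H$:
\begin{equation}\label{h}
h(t,x)=\int_Ge^{-(t-\sigma)}\,\gamma_\beta\bigl(x-X-ws-(u_1-w)(t-\sigma)\bigr)\,d\pi(\sigma,z).
\end{equation}
Here $\beta=\sqrt T\,(t-\sigma)$, and $w$, $u$, $T$ are evaluated at $(\sigma,z)$. We study $h$ in the region
$$
Z=\bigl\{(t,x):\ \ell/\Delta\le s\le2\ell/\Delta,\ \ 1.6\Delta s\le x-X\le2\Delta s\bigr\}.
$$
In $Z$ we have $s\le t_n^3$, $\rho^a=0$ and $0.4\ell\le x-X-ws\le2\ell$. By (\ref{u}), the argument of
$\gamma_\beta$ in (\ref{h}) has the form $y+y'$ with $0.3\ell\le y\le2.1\ell$ and $|y'|\le\sqrt{2d}\,\beta$.

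Either $\beta\ge0.1\ell/\sqrt{2d}$ or $y+y'\ge0.2\ell$. In both cases $\gamma_\beta(y+y')\le C/\ell$ and
$|\gamma_\beta'(y+y')|\le C/\ell^2$. On $G''$ we have $\ell\le\beta\le4\ell$, so that
$\gamma_\beta(y+y')\ge c/\ell$. Therefore
\begin{equation}\label{hb}
c\,3^{-n}\frac k\ell\le h\le C\frac k\ell,\qquad|\partial_xh|\le C\frac k{\ell^2}\qquad\hbox{in }Z .
\end{equation}
Moreover, for $(t,x)\in Z$ the function $H(t,x,\cdot)$ is carried by velocities with
\begin{equation}\label{hv}
v_1=\frac{x-z}{t-\sigma}=w+\frac{x-X-ws}{t-\sigma}\le1.2\Delta+2\ell t_n^{-3/2}\le1.3\Delta .
\end{equation}

Next we show that the remainder $\widetilde f$ has small mass. Let $\ell/\Delta\le s\le2\ell/\Delta$. As
functions of $x$, the Gaussians in (\ref{h}) have standard deviations at most $2t_n^4$ and centers within
$Ct_n^4$ of $X$, while $\omega=1$ for $|x-X|\le\Delta t_n$. By Chebyshev's inequality and (\ref{G}),
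$$
\int\omega h\,dx\ge(1-Ct_n)\,\pi(G)\ge k(1-Ct_n^{1/2}).
$$
Subtracting this and the masses of $F^a$, $F^b$ from (\ref{mass}), we obtain
\begin{multline}\label{rem}
\iint\omega\widetilde f(t)\le(1-e^{-t})(m+m^b)-k(1-Ct_n^{1/2})+C\Delta^{-2}E_n\\
\le Ct_n^{1/2}k .
\end{multline}
Here we used that $tm\le k(1+t_n^2)$ and $tm^b\le Cnt_nk$.

{\it Step 4: a hot region.} Fix $s\in[\ell/\Delta,2\ell/\Delta]$ and let $Z_s$ be the corresponding section
of $Z$. By (\ref{dens}) and the inequality $\theta\le t_n^{10}\ell$, the function $\rho^b(t,\cdot)$ is supported
in the interior of $Z_s$, and
$$
\max_x\rho^b\ge c\,n\frac k\ell,\qquad|\partial_x\rho^b|\le Cn\frac k{\ell^2}.
$$
By (\ref{hb}), for large $n$ the difference $\rho^b-h$ changes sign on $Z_s$. So it vanishes at some point.
By the derivative bounds and the lower bound in (\ref{hb}), there is an interval of length
$c\,3^{-n}\ell/n$ around this point on which
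\begin{equation}\label{cmp}
h/4\le\rho^b\le4h .
\end{equation}
This interval lies in $Z_s$, because $\rho^b$ is positive on it.

Let $Z'$ be the set of points of $Z$ at which (\ref{cmp}) holds and, in addition,
$$
\int\widetilde f\,dv\le h,\qquad\int g^2f\,dv\le\Delta^2h .
$$
By Chebyshev's inequality, (\ref{hb}), (\ref{rem}) and Lemma \ref{up}, the two additional conditions remove
from $Z_s$ a set of length at most $C3^nt_n^{1/2}\ell$. Hence every section of $Z'$ has length at least
$4^{-n}\ell$, and
\begin{equation}\label{area}
|Z'|\ge4^{-n}\ell^2/\Delta .
\end{equation}

On $Z'$ we have $h\le\rho\le6h$. The inequality $|v|^2\le2g^2+8\Delta^2$ gives $|u|^2+dT\le10\Delta^2$ there.
The function $F^b$ is carried by $\{v_1\ge1.6\Delta\}$. Together with (\ref{hv}), (\ref{cmp}) and (\ref{two}),
this gives $T\ge c\Delta^2$. It follows that
\begin{equation}\label{hot}
\int M[f](t,x,v_1,v')\,dv'\ge c\,\frac h\Delta\ge c\,3^{-n}\frac k{\ell\Delta}
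\quad\hbox{for }(t,x)\in Z',\ \ |v_1|\le30\Delta .
\end{equation}

{\it Step 5: arrival at the next beam.} Let $(\bar t,\bar x)\in\Omega_{n-1}$ and
$\bar w=w_{n-1}(\bar t,\bar x)\in[2\Delta,4\Delta]$. Then
$$
\frac{\bar x}{\bar t}=\bar w+(6\Delta-\bar w)\frac{t_{n-1}}{\bar t}\in[\bar w+4\Delta,\,20\Delta].
$$
For $(t,x)\in Z'$ the velocity $v_1=(\bar x-x)/(\bar t-t)$ differs from $\bar x/\bar t$ by at most
$C\Delta t_n/t_{n-1}$. So it lies in $[\bar w+\Delta_{n-1},30\Delta]$. Integrate (\ref{duh}) at the point
$(\bar t,\bar x)$ over $\{v_1\ge\bar w+\Delta_{n-1}\}$ and substitute $x=\bar x-(\bar t-t)v_1$. Using
(\ref{hot}), (\ref{area}) and (\ref{ell}), we get for a.e. $(\bar t,\bar x)\in\Omega_{n-1}$
\begin{multline*}
J_{n-1}[f](\bar t,\bar x)\ge\iint_{Z'}\frac{e^{-(\bar t-t)}}{\bar t-t}
\int M[f]\Bigl(t,x,\frac{\bar x-x}{\bar t-t},v'\Bigr)\,dv'\,dx\,dt\\
\ge c\,12^{-n}\frac{k\ell}{\Delta^2}\ge c\,12^{-n}t_n^3\sqrt q\ge t_n^4\sqrt q .
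\end{multline*}
The lemma is proved.
\end{proof}

It remains to prove the lower bound in Proposition \ref{pr}. Put $q_n=t_n^{24}E_{n+1}$. Then
$q_n\ge\exp(-(5/2)^n)$ for $n\ge n_0$. Since $t_{n-1}=t_n^{2/3}$, we have
$$
t_n^4\sqrt{q_n}=t_n^{16}E_n=q_{n-1}.
$$
By (\ref{duh}) and (\ref{appr}), $f\ge e^{-t}E_{N+1}\MM$. So $J_N[f]\ge cE_{N+1}\ge q_N$ on $\Omega_N$.
Lemma \ref{low} and descending induction give $J_n[f]\ge q_n$ a.e. on $\Omega_n$ for all $n_0\le n\le N$.
The area of $\Omega_n$ is at least $\Delta_nt_n^2/8\ge t_n^3$. Hence $\Psi_n[f]\ge t_n^{27}E_{n+1}$.
This completes the proof of Proposition \ref{pr} and of Theorem \ref{th1}.

\end{document}
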